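\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{homotopy_theorem}{Homotopy Theorem}
\newtheorem*{cover_theorem}{Branched Cover Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\CP{{\mathbb{CP}}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cY{{\mathcal Y}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\hocolim}{hocolim}

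\begin{document}

\title[Sausages and String]{Sausages and String:\\ hyperbolic components are aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d>1$ a {\em hyperbolic component of degree $d$} is a connected component of
the space of degree $d$ rational maps whose critical points all converge to attracting
cycles. We prove that every hyperbolic component, modulo M\"obius conjugacy, is an
aspherical orbifold, and that monodromy identifies its fundamental group with an
explicit group of mapping classes of the sphere relative to the Julia set. No
assumption is made on the Julia set.

The proof rests on a purely topological theorem: the space of branched covers between
two planar surfaces, with given boundary values, has the weak homotopy type of the
space of all maps. In particular, all genus zero Hurwitz varieties are aspherical.
\end{abstract}

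\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For each $d>1$ let $\Rat_d$ be the space of rational maps of degree $d$. A map is
{\em hyperbolic} if every critical point converges under iteration to an attracting
cycle. Such maps form an open set, whose connected components are the {\em hyperbolic
components}. When the Julia set is connected, a component is a cell, up to M\"obius
conjugacy and a finite ambiguity. When the Julia set is disconnected it can be braided,
and the component can have a great deal of topology.

Calegari \cite{Cal} proved that the polynomial shift locus is a $K(\pi,1)$ in degrees
$3$ and $4$. He suggested that this persists in every degree, and conjectured that a loop
is determined up to homotopy by the way it braids the Julia set. Both questions can be
asked of any hyperbolic component. The purpose of this paper is to answer them for all
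hyperbolic components of rational maps.

Let $f$ be hyperbolic, with Julia set $J$ and Fatou set $\Omega$. Consider the
quasiconformal homeomorphisms of the sphere which preserve $J$, commute with $f$ near
$J$, and commute with $f$ on $\Omega$ up to compactly supported homotopy. Their isotopy
classes rel $J$ form a group $\Mod(f)$.

\begin{homotopy_theorem}
Let $\cH\subset\Rat_d$ be any hyperbolic component, and let $f\in\cH$. The orbifold
$\cH/\PSL_2(\C)$ is the quotient of a contractible complex manifold by a properly
discontinuous action of $\Mod(f)$. The universal cover of $\cH$ is homotopic to $S^3$,
and monodromy gives an exact sequence
$$1\to\pi_1(\PSL_2(\C))=\Z/2\Z\to\pi_1(\cH)\to\Mod(f)\to 1.$$
\end{homotopy_theorem}

This is Theorem~\ref{thm:main}. It applies, for instance, to the component that
contains the shift polynomials, where $\Mod(f)$ is a subgroup of the mapping class group
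of the sphere minus a Cantor set.

The main ingredient does not mention dynamics:

\begin{cover_theorem}
Let $\Sigma$ and $V$ be compact connected planar surfaces with nonempty boundary, and let
$b:\partial\Sigma\to\partial V$ be an orientation-preserving covering. In every homotopy
class of maps $\Sigma\to V$ extending $b$, the branched covers form a nonempty, weakly
contractible space.
\end{cover_theorem}

This is part of Theorem~\ref{thm:covers}. It implies that the rational maps with
prescribed ramification over a finite set, modulo reparameterization, form an aspherical
orbifold. In particular it answers the question in \cite{Cal} of whether every Hurwitz
variety is a $K(\pi,1)$.

Here is the idea. Cut $V$ into disks along arcs. The preimage of these arcs under a
branched cover consists of arcs, whereas for a general map it contains circles too. The
circles tie $\Sigma$ off into {\em sausages} joined by lengths of {\em string}. Since
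$\Sigma$ is planar, some sausage hangs by a single string, and an isotopy of $V$ reels it
in. This occupies \S\S~\ref{sec:hurwitz}--\ref{sec:string}.

Deforming a rational map through branched covers may create unwanted recurrence in the
Fatou set. In \S~\ref{sec:models} we prevent this by making the covers respect a
filtration. Two filtrations can always be intersected, so that the choice of filtration
contributes no topology. In \S~\ref{sec:families} we return to rational maps.

\subsection{Apology}

The word `sausage' is borrowed from \cite{Cal}, where it names a related but different
object. The Homotopy Theorem concerns components of $\Rat_d$; we do not treat their
polynomial slices. Nor do we address the question in \cite{Cal} of whether Hurwitz
varieties are homotopic to $\mathrm{CAT}(0)$ complexes.

\subsection{Other Work}

The case of connected Julia sets is due to Milnor \cite{Milnor_hyp}. In degree $2$ the
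components were analyzed by Rees \cite{Rees}, Goldberg--Keen \cite{GK} and Milnor
\cite{Milnor_quad}. Wang--Yin \cite{WY} determined the topology of the components whose
Julia sets are Cantor sets of circles. The use of mapping class groups of Julia sets goes
back to McMullen \cite{McM}. For polynomials, see Branner--Hubbard \cite{BH},
Blanchard--Devaney--Keen \cite{BDK} and DeMarco--McMullen \cite{DM}, whose trees are
relatives of our flags. Faithfulness of the monodromy of the cubic shift locus is
announced in \cite{Cal} as a theorem of Bavard--Calegari--He.

Edmonds \cite{Edmonds} determined when a map of surfaces is homotopic to a branched cover,
and Gabai--Kazez \cite{GaKa} classified generic branched covers. The Branched Cover Theorem
is a version of their theory with parameters, for planar surfaces. Our patterns are
modeled on complexes of level sets such as Hatcher's \cite{Hatcher}. Dougherty--McCammond
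\cite{DoM} give cell structures for spaces of polynomials with constrained critical
values. Postel-Vinay \cite{PV} studies polynomials with critical values in a rose, and the
maps from the resulting groups to braid groups; the unramified polynomial case of
Corollary~\ref{cor:hurwitz} overlaps with that work.

\section{Hyperbolic components}

\subsection{Markings}

Fix a hyperbolic map $f\in\Rat_d$, with Julia set $J$ and Fatou set $\Omega$. Let $P$ be its
finite set of attracting periodic points. Choose a union $\Delta$ of small closed disks about
$P$, with $f(\Delta)\subset\Int\Delta$ and with $\partial\Delta$ disjoint from the critical
orbits. A {\em trap} is a set $U=f^{-n}(\Delta)$ with $n$ so large that $U$ contains the
critical values. We write $U'=f^{-1}(U)$, so that $U\subset\Int U'$. The traps exhaust
$\Omega$.

A subsurface is {\em incompressible} if each component is $\pi_1$-injective. Every component of
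$\CP^1-U$ maps onto $\CP^1-\Delta$, and so meets $J$. Thus traps are incompressible in
$\Omega$.

\begin{definition}[Marking]
A {\em marking} of a hyperbolic map $F$ is a quasiconformal homeomorphism $\chi$ of $\CP^1$,
taking $J$ to the Julia set of $F$, such that $\chi^{-1}F\chi$ equals $f$ near $J$ and is
homotopic to $f$, as a self-map of $\Omega$, by a compactly supported homotopy. Markings are
{\em equivalent} if they are isotopic rel $J$.
\end{definition}

Thus $\Mod(f)$ is the group of classes of markings of $f$ itself. Let $\hat\cT$ be the set of
pairs $(F,[\chi])$.

Every hyperbolic $F_0$ has a neighborhood on which there is a continuous, uniformly
quasiconformal family $\xi_F$, with $\xi_{F_0}$ the identity, conjugating $F_0$ to $F$ on a
fixed neighborhood of the Julia set. (Hold a trap fixed, move its preimage holomorphically,
pull back, and apply the $\lambda$-lemma \cite{MSS}.) We use the maps
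$F\mapsto(F,[\xi_F\chi])$ as charts on $\hat\cT$. Since $f$ is expanding on $J$, a
homeomorphism of $J$ which commutes with $f$ and is close to the identity is the identity.
Hence every continuous family of marked maps defines a continuous map to $\hat\cT$.

It follows that $\hat\cT$ is a covering space of a union of hyperbolic components, and that
$\Mod(f)$ acts simply transitively on the fibers. Let $\cT\subset\hat\cT$ be the complex
submanifold where $\chi$ fixes three chosen points of $J$. Then
$\hat\cT=\cT\times\PSL_2(\C)$. Our goal is to show that $\cT$ is contractible.

\subsection{Two tools}

From now on {\em contractible} means nonempty and weakly contractible, and an
{\em equivalence} of spaces is a weak homotopy equivalence. Spaces of smooth objects have the
$C^\infty$ topology.

The first tool is the topology of surface diffeomorphisms \cite{ES,Epstein,Gramain}. Let
$\Sigma$ be a compact connected surface with nonempty boundary, possibly with an interior base
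point $p$. Let $\cD$ be the identity component of the group of diffeomorphisms fixing
$\partial\Sigma\cup p$ pointwise.
\begin{enumerate}
\item[(D1)] The group $\cD$ is contractible. So is the $\cD$-orbit of any system of disjoint
proper arcs and circles in $\Sigma-p$ in which no circle bounds a disk in $\Sigma-p$.
\item[(D2)] Let $p\in A\subset R\subset\Int\Sigma$ be connected incompressible subsurfaces, with
$A$ compact and $R$ open. Among embeddings of $A$ in $\Int\Sigma$ isotopic rel $p$ to the
inclusion, those with image in $R$ form a subspace whose inclusion is an equivalence.
\end{enumerate}
We also use isotopy extension with parameters freely.

The second tool is a nerve theorem. Let $\cP$ be a poset, with order complex $|\cP|$. A
{\em directed cover} of a space $X$ is a family of open sets $X_a$, for $a\in\cP$, such that
$X_b\subset X_a$ when $a\le b$, and such that $\{a: x\in X_a\}$ is nonempty and directed for
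every $x$. In this situation $\hocolim X_a\to X$ is an equivalence \cite[Thm.~A.3.1]{Lurie}.
If all the $X_a$ are contractible, it follows that $X$ is equivalent to $|\cP|$, naturally with
respect to inclusions of such covers.

\section{Hurwitz spaces}\label{sec:hurwitz}

Until the end of \S~\ref{sec:string}, let $\Sigma$ and $V$ be compact connected oriented planar
surfaces with nonempty boundary, and let $b:\partial\Sigma\to\partial V$ be a smooth
orientation-preserving covering. All maps $\Sigma\to V$ extend $b$, and take interior to
interior.

\begin{definition}[Hurwitz space]
Let $M\subset\Int\Sigma$ be a finite set of marked points. The {\em Hurwitz space}
$\Hur(\Sigma,M)$ is the set of branched covers $g:\Sigma\to V$, modulo precomposition with
homeomorphisms isotopic to the identity rel $\partial\Sigma\cup M$. To obtain a basic
neighborhood of $g$, choose small disjoint disks about the critical values and the points of
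$g(M)$, and allow $g$ to vary over these disks.
\end{definition}

This is the usual topology, in which critical values may collide. Near a critical point, the
deformations are given by the coefficients of $z^m+a_2z^{m-2}+\cdots+a_m$. When covers are
represented by rational functions, the topology agrees with that of the coefficients; see
e.g.\/ \cite{ZO}. Two properties are immediate from the definition.
\begin{enumerate}
\item[(H1)] Homeomorphisms of $V$ rel boundary act continuously by postcomposition.
\item[(H2)] Cut $V$ along disjoint proper arcs. Consider the covers whose critical values and
marked values miss these arcs, and for which the labeled preimage of the arcs is in a given
isotopy class. They form an open set, which is the product of the Hurwitz spaces of the
complementary regions.
\end{enumerate}

\begin{lemma}[Disks]\label{lem:disk}
If $V$ is a disk then $\Hur(\Sigma,M)$ is contractible. So is the subspace on which one given
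marked point has a given image.
\end{lemma}
\begin{proof}
Identify $\Int V$ with $\C$, and $\partial V$ with the circle of directions at infinity. A
branched cover becomes a rational function $R$ with one pole, of prescribed order, for each
circle of $\partial\Sigma$. The identification of that circle with the directions at the pole is
determined by one direction which $R$ takes to the positive real direction. Put the first pole
at $\infty$, with positive real direction, and make $R$ monic there. This fixes the coordinate
up to translation.

The other poles with their directions, and the marked points, form a point in a torus bundle $C$
over a space of ordered configurations in $\C$. The space $C$ is aspherical, and its fundamental
group is the mapping class group of $\Sigma$ rel $\partial\Sigma\cup M$. For a given point of
$C$, the leading coefficient of $R$ at each finite pole lies on a given open ray, and the lower
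coefficients of the partial fraction expansion are arbitrary. Thus $\Hur(\Sigma,M)\times\C$ is a
bundle with nonempty convex fibers over the universal cover of $C$.

The second claim follows because evaluation at a marked point is a fiber bundle over $\Int V$,
by (H1).
\end{proof}

A {\em smooth branched cover} is a triple $(g,j',j)$, where $j'$ and $j$ are smooth complex
structures on $\Sigma$ and $V$, and $g$ is a smooth map which is a holomorphic branched cover for
these structures. We denote the space of these by $\Br$. If base points $p\in\Int\Sigma$ and
$q\in\Int V$ are given, all maps and homotopies are required to take $p$ to $q$. We write $\Hur$
for the corresponding Hurwitz space, in which $p$, if present, is the only marked point.

The map $(g,j',j)\mapsto([g],j)$ is a principal $\cD$-bundle. Indeed, the polynomial
deformations above, written in isothermal coordinates and cut off in an annulus, give local
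sections; and two points in a fiber differ by a unique homeomorphism, which is holomorphic and
hence smooth. Since $\cD$ and the space of $j$ are contractible, every open subset of $\Hur$ is
equivalent to its preimage in $\Br$.

\begin{theorem}[Branched covers]\label{thm:covers}
Let $\phi$ be a homotopy class of maps $\Sigma\to V$ rel boundary, with or without base points.
The space $\Br_\phi$ of smooth branched covers in this class is contractible, and so is its image
$\Hur_\phi$.

In the based case, suppose moreover that
$$A_1\subset\cdots\subset A_k\subset\Int\Sigma\quad\text{and}\quad
B_1\subset\cdots\subset B_k\subset\Int V$$
are compact connected incompressible subsurfaces with the base points in their interiors, each
equal to the next or contained in its interior. Suppose that
$\phi_*\pi_1(A_i,p)\subset\pi_1(B_i,q)$ for all $i$. Then the subspace of $\Br_\phi$ where
$g(A_i)\subset\Int B_i$ for all $i$ is contractible.
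\end{theorem}

We call a map {\em constrained} if it takes each $A_i$ into $\Int B_i$. The proof takes up the
next two sections. We write it for the constrained case; for the other cases, omit the $A_i$ and
$B_i$, and if necessary the base points.

\section{Patterns}

Since $V$ is planar, each complementary component of $B_i$ in $B_{i+1}$ meets
$\partial B_{i+1}$, and similarly for $B_k$ in $V$. So $V$ has a spine $\Gamma$ which is a rose
based at $q$, with nested subroses $\Gamma_i$ that are spines of the $B_i$. After an isotopy, the
$B_i$ are thin standard neighborhoods of the $\Gamma_i$.

Across the middle of each petal $e$ put a {\em band}, foliated by an open interval of proper arcs
called {\em levels}. The band misses $B_i$ unless $e\subset\Gamma_i$. Let $A_e$ be the largest
$A_i$ with $e\not\subset\Gamma_i$, or the empty set if there is none. A {\em cut} is a finite set
$S$ of levels, with at least one in each band. It divides $V$ into disks, which we call
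{\em pieces}.

Let $u$ be a smooth map in the class $\phi$, transverse to $S$. The components of $u^{-1}(S)$ are
{\em leaves}. Each leaf is labeled by its level, and cooriented. A maximal family of closed leaves
parallel in $\Sigma-p$ spells an edge path in the graph dual to $S$.

\begin{definition}[Pattern]
The system $u^{-1}(S)$ is {\em reduced} if no closed leaf bounds a disk in $\Sigma-p$, and none of
these edge paths backtracks. A {\em pattern} over $S$ is the $\cD$-orbit of a reduced system, and
the members of the orbit are its {\em positions}. A position is {\em admissible} if, for every
$e$, the leaves over the band of $e$ miss $A_e$.

Let $\cP$ be the set of patterns, over all cuts, that have an admissible position. We order it by
declaring that forgetting levels makes a pattern smaller. Let $\cA\subset\cP$ consist of the
patterns with no closed leaves.
\end{definition}

A pattern determines the homotopy class of $u$, since the pieces are contractible. By using
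geodesic representatives in $\Sigma-p$, one sees that a pattern is in $\cP$ as soon as each leaf
separately can be isotoped off the relevant $A_e$.

Every transverse $u$ has a {\em reduced pattern}: delete the closed leaves that bound disks in
$\Sigma-p$, and then freely reduce the edge paths. Each deletion is realized by a homotopy, which
pushes the image of a disk or annulus across a level. Reduction commutes with forgetting levels.

\begin{lemma}[Constraints]\label{lem:constraints}
Let $\Lambda\in\cP$ be a pattern over $S$. Let $E$ be the space of smooth maps, or the space of
smooth branched covers, which are transverse to $S$ with preimage a position of $\Lambda$. Then
the inclusion of the constrained maps in $E$ is an equivalence.
\end{lemma}
\begin{proof}
Remove from $\Int V$ the levels of $S$ that miss $\Gamma_i$, and let $B_i^+$ be the component
containing $q$. The position $u^{-1}(S)$ is admissible if and only if $u(A_i)\subset B_i^+$ for
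all $i$. Choose a flow on $V$, fixing $\partial V\cup q$ and preserving each level of $S$, which
pushes the interior towards $\Gamma$ and the central piece towards $q$. It takes each $B_i$ into
itself, and eventually carries any compact subset of $B_i^+$ into $\Int B_i$. Postcomposing with
the flow (and transporting $j$) shows that the constrained maps are equivalent to the maps with
admissible position.

The map from $E$ to the space of positions is $\cD$-equivariant, and so is a fibration. It
therefore suffices to show that the inclusion of the admissible positions in all positions is an
equivalence. Fix an admissible position. Remove from $\Int\Sigma$ its leaves over the levels that
miss $\Gamma_i$, and let $R_i$ be the component containing $A_i$. For $\eta\in\cD$, the image of
our position under $\eta^{-1}$ is admissible if and only if $\eta(A_i)\subset R_i$ for all $i$.
Impose these conditions one at a time, in the order $i=k,\dots,1$. By (D2) and isotopy extension,
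each step is an equivalence.
\end{proof}

\begin{proposition}[All patterns]\label{prop:all}
$|\cP|$ is contractible.
\end{proposition}
\begin{proof}
Let $\cC$ be the space of constrained smooth maps in the class $\phi$. The surfaces $B_i$ and $V$
are aspherical, and their inclusions are $\pi_1$-injective. Obstruction theory, applied
successively over $A_1,\dots,A_k,\Sigma$, shows that $\cC$ is contractible.

For $\Lambda\in\cP$ over $S$, let $\cC_\Lambda\subset\cC$ consist of the maps transverse to $S$
with reduced pattern $\Lambda$. By Sard's theorem these sets form a directed cover. Let
$\cC'_\Lambda\subset\cC_\Lambda$ consist of the maps whose preimage of $S$ is already reduced. The
transverse maps with a given position as preimage form a contractible space, since the levels and
the pieces are contractible. So $\cC'_\Lambda$ is contractible, by (D1) and
Lemma~\ref{lem:constraints}. In the diagram
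$$\hocolim\cC'_\Lambda\to\hocolim\cC_\Lambda\to|\cP|$$
the composition is therefore an equivalence, and the middle term is equivalent to $\cC$.
\end{proof}

\begin{proposition}[Arc patterns]\label{prop:arcs}
The constrained subspace of $\Br_\phi$ is equivalent to $|\cA|$.
\end{proposition}
\begin{proof}
If a cut misses the critical values of a constrained branched cover, its preimage is an admissible
position of a pattern in $\cA$. This gives a directed cover indexed by $\cA$.

Conversely, let $\Lambda\in\cA$. Because $b$ preserves orientation and the leaves are cooriented,
the two ends of a leaf map to the two different ends of its level. Map each leaf homeomorphically
to its level. Then each complementary region is a planar surface whose boundary covers the
boundary of a piece, preserving orientation. By (H2) and Lemma~\ref{lem:disk}, the branched covers
with pattern $\Lambda$ form a contractible space. By Lemma~\ref{lem:constraints}, so do the
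constrained ones.
\end{proof}

\section{Sausages and string}\label{sec:string}

It remains to compare $\cA$ with $\cP$. Give $\Int V$ a complete hyperbolic metric of infinite area
in which all the levels are geodesics.

Let $\sigma$ be a nonempty set of disjoint, nontrivial, pairwise nonisotopic circles in
$\Sigma-p$, which occurs as the set of classes of closed leaves of some pattern. Pinching each
circle to a node turns $\Sigma$ into a union of planar surfaces and spheres $\Sigma_a$, the
{\em sausages}. Since $\Sigma$ is planar, they are joined in a tree. Let $M_a\subset\Sigma_a$
consist of the nodes, together with $p$ if it lies in $\Sigma_a$.

\begin{definition}[Strung map]
A {\em strung map} of type $\sigma$ consists of
\begin{enumerate}
\item a point of $\Hur(\Sigma_a,M_a)$ for each sausage with boundary;
\item a constant map to $\Int V$ for each sausage without boundary; and
\item for each $c\in\sigma$ a geodesic segment in $\Int V$, the {\em string} at $c$, joining the
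images of the two sides of the node.
\end{enumerate}
Mapping an annulus about each $c$ onto its string gives a homotopy class of maps $\Sigma\to V$. We
require that $p$ maps to $q$, and that this class is $\phi$.
\end{definition}

The {\em leaves} of a strung map over a level are the arcs of its preimage, together with one copy
of $c$ for each time the string at $c$ crosses the level. A level in the band of $e$ is {\em good}
if it contains no critical value or marked value, and each of its leaves can be isotoped off $A_e$.
This is an open condition on the level and the strung map. A cut is {\em good} if its levels are.
Since geodesics do not backtrack, a good cut determines a pattern in $\cP$.

For $\tau\subset\sigma$, let $Z^\tau$ be the space of strung maps which have a good cut missing the
strings at all the circles of $\tau$.

\begin{lemma}[Reeling in]\label{lem:reel}
Let $\Sigma_0$ be a sausage which has just one node $c$ and does not contain $p$. For every
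$\tau\subset\sigma-c$, the inclusion $Z^{\tau\cup c}\to Z^\tau$ is an equivalence.
\end{lemma}
\begin{proof}
Take a map of pairs $(D^n,S^{n-1})\to(Z^\tau,Z^{\tau\cup c})$. Cover $D^n$, and also $S^{n-1}$, by
finitely many compact sets, on each of which a single cut witnesses membership in $Z^\tau$,
respectively $Z^{\tau\cup c}$.

Push the $\Sigma_0$ end of the string at $c$ along the string to its other end, by an isotopy of $V$
supported within distance $\epsilon$ of the string. A bump function makes this isotopy depend
continuously on the string. Postcompose the map on $\Sigma_0$ with the isotopy, shorten the string
accordingly, and leave the other sausages and strings alone. This deforms our family of strung maps
until the string at $c$ is a point.

Choose $\epsilon$ so small that a witnessing level which misses the string also misses the support
of the isotopy. Such a level stays good, and keeps the same leaves. In particular, $S^{n-1}$ stays
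in $Z^{\tau\cup c}$.

Suppose instead that a witnessing level, in the band of $e$, crosses the string. Then $c$ is one of
its leaves, so $A_e$ can be isotoped off $c$. If nonempty, $A_e$ is connected and contains $p$, so it
then lies on the side of $c$ away from $\Sigma_0$. Thus neither $c$ nor a leaf in $\Sigma_0$ can
spoil a level in this band. At each moment of the deformation, a generic nearby level is therefore
good, and misses the strings of $\tau$.

Hence $D^n$ stays in $Z^\tau$. At the end the string at $c$ is a marked value, which every good cut
misses. So $D^n$ ends in $Z^{\tau\cup c}$.
\end{proof}

\begin{proposition}[No closed leaves]\label{prop:closed}
The inclusion $|\cA|\to|\cP|$ is an equivalence.
\end{proposition}
\begin{proof}
Let $\cP_n$ consist of the patterns with at most $n$ isotopy classes of closed leaves, so that
$\cP_0=\cA$. For $\sigma$ with $n$ elements and $\tau\subset\sigma$, let $\cY^\tau_\sigma\subset\cP$
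consist of the patterns whose arcs can be isotoped off $\sigma$, and whose closed leaves are all
isotopic to circles of $\sigma-\tau$. These sets are closed under forgetting levels. The complex
$|\cP_n|$ is obtained from $|\cP_{n-1}|$ by attaching each $|\cY_\sigma^\emptyset|$ along
$\bigcup_{c'\in\sigma}|\cY_\sigma^{c'}|$. It suffices to show that this union is equivalent to
$|\cY_\sigma^\emptyset|$.

Good cuts give a directed cover of $Z^\tau$ indexed by $\cY^\tau_\sigma$. A pattern in
$\cY_\sigma^\tau$ amounts to an arc pattern on each sausage and a reduced edge path at each node.
The edge path determines the string from its endpoints. So the strung maps with a given pattern form
a product, whose factors are open pieces, points, and Hurwitz spaces over pieces. As in
Proposition~\ref{prop:arcs}, this product is contractible. Thus $Z^\tau$ is equivalent to
$|\cY_\sigma^\tau|$, naturally in $\tau$.

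The tree of sausages has at least two ends, so we may choose $\Sigma_0$ and $c$ as in
Lemma~\ref{lem:reel}. Then $|\cY_\sigma^{\tau\cup c}|\to|\cY_\sigma^\tau|$ is an equivalence for every
$\tau\subset\sigma-c$. The case $\tau=\emptyset$ says that $|\cY_\sigma^c|$ is equivalent to
$|\cY_\sigma^\emptyset|$. The other $|\cY_\sigma^\tau|$ are the intersections of the subcomplexes
$|\cY_\sigma^{c'}|$ with $c'\ne c$. By gluing, $|\cY_\sigma^c|$ is also equivalent to the union.
\end{proof}

Propositions~\ref{prop:all}, \ref{prop:arcs} and \ref{prop:closed} prove Theorem~\ref{thm:covers}.

\begin{example}[Genus 2]
Planarity cannot be dropped. Let $\Sigma$ have genus $2$ and one boundary circle, let $V$ be a disk,
and let $b$ have degree $2$. The space of all maps is connected. But the isotopy class of the covering
involution is a locally constant function on the branched covers, and it takes infinitely many values.
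\end{example}

\begin{corollary}[Hurwitz varieties]\label{cor:hurwitz}
Let $Q\subset\CP^1$ be finite and nonempty. The degree $d$ rational maps with prescribed multiplicities
over each point of $Q$, modulo precomposition with $\PSL_2(\C)$, form an orbifold with aspherical
components.

If $Q\subset\C$, each component of the space of monic centered polynomials with prescribed
multiplicities over $Q$ is a $K(\pi,1)$, and its fundamental group injects into the braid group of the
preimage of $Q$.
\end{corollary}
\begin{proof}
Let $V$ be the sphere with the points of $Q$ (and in the second case $\infty$) blown up to circles of
directions. The space in question is covered by $\Hur$, whose components are contractible.

In the polynomial case, pass to the finite cover on which the preimages of $Q$ are labeled, and are given
directions lying over fixed directions at $Q$. The fundamental group of a component is the stabilizer of
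a class $\phi$ in the mapping class group of $\Sigma$ rel boundary. The kernel of the map from this
mapping class group to the braid group is generated by twists about the boundary circles over $Q$. A
nontrivial product of these changes the image under $\phi$ of some arc from one of those circles to the
circle at infinity. So the monodromy is injective on a subgroup of finite index. Its kernel is then
finite, and the fundamental group of an aspherical manifold is torsion-free.
\end{proof}

\section{Models}\label{sec:models}

\subsection{Straightening}

We return to the hyperbolic map $f$, and fix a trap $U$. From now on $V$ denotes the union of the
components of $U$ that meet $P$. Each of them contains exactly one point of $P$.

\begin{definition}[Model]
A {\em model} is a smooth branched cover $(g,j',j)$ from $U'$ to $U$ such that
\begin{enumerate}
\item $g$ agrees with $f$ on $\partial U'\cup P$, and is homotopic to $f$ rel this set;
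\item $j'=j$ near $P$; and
\item all orbits of $g$ converge uniformly to $P$.
\end{enumerate}
In a {\em family} of models over a compact space, the data vary continuously, and (2) holds on a common
neighborhood of $P$.
\end{definition}

By (1), the map $g$ acts on components as $f$ does, so a fixed iterate takes $U'$ into $V$. By (2), (3)
and the Schwarz Lemma, the cycles in $P$ are attracting. It follows that (3) is uniform in a family.

Extend a model by $f$ to a map $G$ of the sphere. Pulling back $j$ from a neighborhood of $P$ gives a
$G$-invariant measurable conformal structure on $\Omega$, which has full measure. Its dilatation is
bounded, since $G$ is holomorphic outside $U'$, and a fixed iterate takes $U'$ into the set where $j$ is
invariant. Let $w$ be the quasiconformal map that straightens this structure and fixes our three points
of $J$. Then $wGw^{-1}$ is a hyperbolic rational map, and $w$ is a marking. We call this point of $\cT$
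the {\em straightening} of the model.

In a family, the Beltrami coefficients are uniformly bounded away from $1$, and converge almost everywhere
when the parameter converges. So straightening is continuous, by Ahlfors--Bers \cite{AB}.

\subsection{Flags}

A subgroup of the fundamental group of a based surface is {\em geometric} if it is carried by a compact
connected incompressible subsurface with the base point in its interior. Pushing the base point shows that
conjugates of geometric subgroups are geometric. Intersecting subsurfaces with geodesic boundary shows that
{\em the intersection of two geometric subgroups is geometric}. A finite chain of geometric subgroups is
carried by a nested chain of subsurfaces, unique up to based isotopy. We apply all this to the components
of $V$ simultaneously, with base points $P$. Thus $\pi_1(V)$ denotes a tuple of free groups, which $f_*$
maps to itself.

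\begin{definition}[Flag]
Fix $N>1$. A {\em flag} consists of a finite set $T\subset[0,N]$, containing $0$ and $N$ and with gaps less
than $1$, and an increasing family of geometric subgroups $(H_s)_{s\in T}$, such that $H_0$ is trivial,
$H_N=\pi_1(V)$, and
$$f_*H_s\subset H_{s'}\quad\text{whenever } s'\ge s-1.$$
A {\em flagged model} is a smooth branched cover $(g,j',j)$ satisfying (1), together with subsurfaces $W_s$
carrying the $H_s$, each in the interior of the next, such that $W_N=V$, such that $j'=j$ on $W_0$, and such
that
$$g(W_s)\subset\Int W_{s'}\quad\text{whenever } s'\ge s-1.$$
\end{definition}

A flagged model is a model: orbits descend through the $W_s$ to the union of disks $W_0$, which $g$ maps
holomorphically into its interior. If $T'\subset T$ also contains $0$ and $N$ and has gaps less than $1$,
there is a forgetful map from flagged models over $T$ to flagged models over $T'$.

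\begin{lemma}[Flagged models]\label{lem:flagged}
For every flag, the space of flagged models is contractible.
\end{lemma}
\begin{proof}
Conjugating by isotopies of $V$ shows that this space fibers over the space of chains $(W_s)$, which is
contractible by (D1). So fix the $W_s$. Let $E$ be the space of smooth branched covers that satisfy all the
conditions except perhaps $j'=j$ on $W_0$. It is a product over the components of $U'$, and each factor is
contractible by Theorem~\ref{thm:covers}. For a component meeting $P$, the pairs $(A_i,B_i)$ are the relevant
components of $(W_s,W_{s'})$, where $s'$ is the least element of $T$ with $s'\ge s-1$. The other components
have no base point and no constraints.

By the Riemann mapping theorem with parameters \cite{ES}, there is a diffeomorphism $\theta$ of $W_0$, fixing
$P$, with $\theta^*j'=j$. It depends continuously on $(j',j)$, and is the identity when the two agree on $W_0$.
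The space of pairs of structures on $W_0$ deformation retracts to the diagonal. So we can extend $\theta$, with
the same properties, to a diffeomorphism supported in slightly larger disks. The map
$(g,j',j)\mapsto(g\theta,\theta^*j',j)$ retracts $E$ onto the space we want.
\end{proof}

\begin{proposition}[Filling]\label{prop:filling}
For every $k\ge0$, every family of models over $S^k$ extends to a family over $D^{k+1}$.
\end{proposition}
\begin{proof}
Write $g_t$ for the given maps. We first find flags over the sphere, then extend the flags over the disk, and
finally extend the models.

\smallskip
{\em Flags over the sphere.} Let $\nu\ge0$ be a smooth function on $V$ which vanishes exactly at $P$,
nondegenerately, and set $\rho_t=\sum_{n\ge0}\nu\circ g_t^n$. The sum converges smoothly, because $g_t$ is
holomorphic and attracting near $P$. It has nondegenerate minima at $P$, and $\rho_t\circ g_t=\rho_t-\nu$. Let
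$\kappa\ge0$ be a proper smooth function on $\Int V$ which vanishes near all the sets $g_t(V)$. For $\epsilon$
small and then $C$ large, the functions $\lambda_t=C(\rho_t-\epsilon)+\kappa$ satisfy
$$\lambda_t\circ g_t<\max(\lambda_t-1,0).$$
Moreover $0$ is a regular value, and $\{\lambda_t\le0\}$ is a union of disks about $P$ on which $j'_t=j_t$.

For a regular value $s\ge0$ of $\lambda_t$, take the components of $\{\lambda_t\le s\}$ that meet $P$, and fill
in their complementary disks in $\Int V$. Call the result $W^t_s$, and its fundamental group $H^t_s$. If
$s'\ge\max(s-1,0)$ is another regular value, then $g_t(W^t_s)\subset\Int W^t_{s'}$. This is clear before
filling. If the image of a filled disk met a complementary component of $\Int W_{s'}^t$, it would cover that
component, since $g_t$ is open; but the component meets $\partial V$, and $g_t(V)$ does not. Hence
$f_*H_s^t\subset H^t_{s'}$.

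Choose $N$ so large that for $s\ge N-1$ the surface $W_s^t$ contains $g_t(V)$ in its interior and carries all of
$\pi_1(V)$. At the level $s=N$ we use $V$ itself in place of $W^t_N$. Then any sufficiently dense finite set of
regular values in $[0,N]$, together with $0$ and $N$, makes $g_t$ a flagged model. This structure persists for
nearby $t$, with the same flag.

\smallskip
{\em Flags over the disk.} Fix a point $*\in S^k$. Let $a$ decrease from $N$ to $0$ in the first of the
following formulas, and then increase from $0$ to $N$ in the second:
$$H^t_s\cap H^*_{s+a},\qquad\qquad H^t_{s+a}\cap H^*_s.$$
This deforms $H^t$ through $H^t\cap H^*$ to $H^*$, which does not depend on $t$. So we obtain groups $H^x_s$ for
$x$ in the cone $D^{k+1}$ on $S^k$. For each $x$ they are defined for almost every $s$, by Sard's theorem, and
for such $s$ they are locally constant in $x$. At $s=0$ we use the trivial group and at $s=N$ the whole group,
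in agreement with both formulas. The groups $H^x_s$ are geometric and increasing, and satisfy
$f_*H^x_s\subset H^x_{s'}$ for $s'\ge s-1$, since these properties pass to intersections.

\smallskip
{\em Models over the disk.} Cover $D^{k+1}$ by finitely many open sets $O_i$, with finite sets $T_i$ such that
$(H^x_s)_{s\in T_i}$ is a flag independent of $x\in O_i$. Arrange that for $t\in O_i\cap S^k$ the elements of
$T_i-N$ are regular values of $\lambda_t$. Triangulate the disk so that every closed simplex lies in some
$O_i$. For a simplex $\tau$, let $T_\tau$ be the union of the $T_i$ with $\tau\subset O_i$, and let $\cN_\tau$ be
the space of flagged models for the corresponding flag. If $\tau'$ is a face of $\tau$ then
$T_{\tau'}\supset T_\tau$, so there is a forgetful map $\cN_{\tau'}\to\cN_\tau$.

For the simplices of $S^k$, the first step provides maps $\tau\to\cN_\tau$ compatible with the forgetful maps.
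Every $\cN_\tau$ is contractible by Lemma~\ref{lem:flagged}, so we can extend this system over the remaining
simplices by induction on dimension. Forgetting the flags gives the required family.
\end{proof}

\section{Families of rational maps}\label{sec:families}

To finish the proof we must show that every sphere in $\cT$ comes from a family of models. The difficulty is that
markings can be chosen continuously only in small charts. We resolve it with a canonical representative of each
isotopy class.

We use the following facts. For a $K$-quasiconformal homeomorphism $h$ of the hyperbolic plane, the
Douady--Earle extension \cite{DE} of its boundary values is a diffeomorphism at distance at most $C(K)$ from $h$.
It is natural under isometries of domain and range, and converges smoothly on compact sets when the boundary
values converge uniformly. By Earle--McMullen \cite{EM}, two quasiconformal maps of the sphere that agree on $J$
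are isotopic rel $J$ if and only if, on $\Omega$, they are joined by a homotopy with tracks of bounded hyperbolic
length; equivalently, they have lifts to the universal covers of the components with equal boundary values.
Finally, $J$ is uniformly perfect \cite{MR}, so the injectivity radius of $\Omega$ is bounded below. All distances
in this section are hyperbolic.

\begin{proposition}[Lifting]\label{prop:lifting}
Every continuous map $t\mapsto(F_t,[\chi_t])$ from $S^k$ to $\cT$ is the straightening of a family of models, for
some trap $U$.
\end{proposition}
\begin{proof}
Cover $S^k$ by finitely many compact sets lying over charts of $\cT$. On each, choose the $\chi_t$ continuously,
with bounded dilatation, and with the homotopies from $\chi_t^{-1}F_t\chi_t$ to $f$ supported in a fixed compact
set. Let $\Omega_t$ be the Fatou set of $F_t$. Applying the Douady--Earle extension on each component gives
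diffeomorphisms $\psi_t:\Omega\to\Omega_t$. These depend only on $[\chi_t]$, so they form a single continuous
family over $S^k$.

\smallskip
{\em The $\psi_t$ are almost conjugacies near $J$.} Choose lifts to universal covers so that
$\tilde F_t\tilde\chi_t=\tilde\chi_t\tilde f$ over the complement of a compact set. Let $z_n$ leave every compact
subset of $\Omega$, and let $t_n$ be arbitrary. Larger and larger balls about $f(z_n)$ miss the critical values, so
$\tilde f$ has inverse branches on them. By the Schwarz Lemma, after recentering the domain at $z_n$ and the range
at $f(z_n)$ by isometries, $\tilde f$ converges to the identity. The same holds for $\tilde F_{t_n}$ at
$\chi_{t_n}(z_n)$. Therefore the maps $\tilde\chi_{t_n}$, recentered at $z_n$ and at $f(z_n)$, subconverge to the
same quasiconformal map. Their Douady--Earle extensions then converge smoothly to the same diffeomorphism.

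Define $\beta_t$ outside a compact set by $\tilde\beta_t=\tilde F_t^{-1}\tilde\psi_t\tilde f$, using these inverse
branches. We have shown that $\psi_t^{-1}\beta_t$ tends to the identity in $C^1$ as we approach $J$, uniformly in
$t$. By the bound on the injectivity radius, $\beta_t$ is the only solution of $F_t\beta_t=\psi_tf$ close to
$\psi_t$. So it too is independent of the chart.

\smallskip
{\em The models.} Fix a trap $U_0$, and a smooth function $\varrho_0:\Omega\to[0,1]$ which is $0$ near $U_0$ and
$1$ near $\Omega-\Int U_0'$. Set $U=f^{-n}(U_0)$ and $\varrho=\varrho_0\circ f^n$. By the Schwarz Lemma, the
gradient of $\varrho$ is bounded independently of $n$. Move each $z$ a fraction $\varrho(z)$ of the way along the
short geodesic to $\psi_t^{-1}\beta_t(z)$, and then apply $\psi_t$. For large $n$ the result is a diffeomorphism
$\psi'_t:\Omega\to\Omega_t$, equal to $\psi_t$ near $U$ and to $\beta_t$ near $\partial U'$.

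The map $g_t=(\psi_t')^{-1}F_t\psi_t'$ has degree $d$, and agrees with $f$ near $\partial U'$. Counting preimages
shows that $g_t^{-1}(\partial U)=\partial U'$, and then that $g_t^{-1}(U)=U'$. The chosen lifts of $g_t$ and $f$
agree over $\partial U'$. Since $U$ is incompressible, the two maps $U'\to U$ are homotopic rel $\partial U'$.

We must also arrange agreement on $P$. Choose a lift of each point of $P$ to the universal cover of its component of
$V$, and lifts of $f$ that permute these points. The homotopy determines corresponding lifts $\tilde g_t$,
continuously in $t$. The first return map of $F_t$ to a periodic Fatou component is strictly contracting, uniformly
on compact sets. So the first return map of $\tilde g_t$ is a contraction in the path metric pulled back by
$\psi_t'$, and has a unique fixed point, which varies continuously. The universal covers are contractible, so there
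is a continuous family of diffeomorphisms, supported in $\Int V$ and isotopic to the identity rel $\partial V$, whose
canonical lifts carry the chosen lifts of $P$ to these fixed points. Precompose $\psi'_t$ with this family. Now
$g_t$ is homotopic to $f$ rel $\partial U'\cup P$. With $j_t'$ and $j_t$ both pulled back by $\psi_t'$, we have a
family of models.

\smallskip
{\em Their straightenings.} Fix $t$, and let $G$ be the extension of $g_t$ by $f$. Over $U'-\Int U$, the geodesic
homotopy from $\chi_t$ to $\psi_t'$ has tracks of length at most some $C$ independent of $n$. For large $n$, the map
$\chi_t$ is a conjugacy outside $\Int U$, and these tracks are far from the closure $X$ of the critical orbits of
$F_t$. So they have length at most $2C$ in $\Omega_t-X$.

If $f^m(z)\in U'-\Int U$, lift the track at $f^m(z)$ under $F_t^m$, starting at $\chi_t(z)$, and let $\Psi(z)$ be
the endpoint. On $U'$ put $\Psi=\psi_t'$. By the construction of $\beta_t$, these definitions agree along
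$\partial U'$ and its preimages. Thus $\Psi:\Omega\to\Omega_t$ is a local homeomorphism of bounded dilatation, and
$F_t\Psi=\Psi G$.

By the Schwarz Lemma the lifted tracks have length at most $2C$. So $\Psi$ is boundedly homotopic to $\chi_t$. In
particular its lifts to universal covers are proper, and it is a homeomorphism. For the same reason it extends
continuously over $J$ by $\chi_t$. A homeomorphism which is quasiconformal on an open set, and agrees on the
complement with a quasiconformal map of the sphere, is quasiconformal \cite{Rickman}. Therefore $\Psi$ is the map $w$
that straightens $G$, and by Earle--McMullen it is isotopic to $\chi_t$ rel $J$.
\end{proof}

\begin{theorem}[Contractibility]\label{thm:main}
For every hyperbolic rational map $f$, the manifold $\cT$ is contractible. Consequently the Homotopy Theorem holds.
\end{theorem}
\begin{proof}
Let $k\ge0$. By Proposition~\ref{prop:lifting}, any map $S^k\to\cT$ is the straightening of a family of models. By
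Proposition~\ref{prop:filling} the family extends over $D^{k+1}$, and straightening the extension gives a
null-homotopy. So $\cT$ is weakly contractible, and since it is a manifold it is contractible in the usual sense.

In particular $\hat\cT=\cT\times\PSL_2(\C)$ is connected. It is therefore a regular covering of the single component
$\cH$ containing $f$, with deck group $\Mod(f)$. This gives the exact sequence, and shows that the universal cover of
$\cH$ is $\cT\times\mathrm{SL}_2(\C)\simeq S^3$. Finally, $\PSL_2(\C)$ acts properly on $\Rat_d$. So $\Mod(f)$ acts
properly discontinuously on $\cT=\hat\cT/\PSL_2(\C)$, with quotient orbifold $\cH/\PSL_2(\C)$.
\end{proof}

\end{document}
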